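\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem*{theoremA}{Main Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\sql}{\operatorname{sql}}

\begin{document}

\title[Finitely presented simple groups of infinite square width]
{Finitely presented simple groups of infinite square width
without stably unbounded norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finitely presented torsion-free simple group is constructed whose commutator width and square width are infinite, although none of its conjugation-invariant norms is stably unbounded. In particular, its stable commutator length is zero. Commutator length can be made to grow along cyclic subgroups at least as fast as $n/\psi(n)$, for any computable non-decreasing unbounded function $\psi$. Every finitely generated group with decidable word problem embeds in a simple group with these properties, which has torsion only if the given group does.
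\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Alexey Muranov \cite{M2} used small cancellation to obtain a finitely generated simple group in which commutator length is unbounded but stable commutator length is zero. His group is a limit of hyperbolic groups and has no finite presentation. This article shows that the same phenomenon occurs in a \emph{finitely presented} simple group, and with the fastest possible growth of commutator length.

\begin{definition}
The \emph{commutator length} $\cl_G(x)$ of an element $x$ of a group $G$ is the least number of commutators whose product is $x$. The \emph{square length} $\sql_G(x)$ is the least number of squares whose product is $x$. The suprema of their finite values are the \emph{commutator width} and the \emph{square width} of $G$. The \emph{stable commutator length} of $x\in[G,G]$ is $\lim_n\cl_G(x^n)/n$.
\end{definition}

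\begin{definition}
A \emph{conjugation-invariant norm} on $G$ is a subadditive function $\nu\colon G\to[0,\infty)$ that is invariant under inversion and conjugation and vanishes exactly at $1$. It is \emph{stably unbounded} if $\lim_n\nu(x^n)/n>0$ for some $x\in G$.
\end{definition}

The usual way to prove that a perfect group has infinite commutator width is to find a non-zero homogeneous quasi-morphism on it. By Bavard's theorem \cite{Bav}, this is possible exactly when stable commutator length is not identically zero. Caprace and Fujiwara \cite{CF} obtained in this way finitely presented simple groups of infinite commutator width. There are also infinite finitely presented simple groups with zero stable commutator length, such as the amenable group of \cite{OAI2}.

Burago, Ivanov, and Polterovich \cite{BIP} asked whether a group without stably unbounded norms can have a norm that is unbounded on a cyclic subgroup. Muranov's group, which builds on his earlier work \cite{M1}, shows that it can. Other small cancellation limits without stably unbounded norms appear in \cite{CFH}. In many familiar classes of finitely presented groups, on the other hand, a cyclic subgroup that is unbounded in the conjugation-invariant word norm is always detected by a quasi-morphism \cite{BGKM}. No finitely presented group, simple or not, answering the question of \cite{BIP} seems to have been known.

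\begin{theoremA}
Let $B$ be a finitely generated group with decidable word problem, and let $\psi\colon\mathbb N\to\mathbb N$ be computable, non-decreasing, and unbounded. There exists a finitely presented simple group $G$, generated by two elements $a$ and $b$, such that:
\begin{enumerate}
\item $a^2b^2$ and $b^2a^2$ form a basis of a free subgroup $H$, and there is $n_0$ such that
$$\cl_G(h^n)\ge n/\psi(n)\quad\text{for all $h\in H\setminus\{1\}$ and all $n\ge n_0$};$$
\item $\sql_G$ is unbounded on $H$, so that the square width and the commutator width of $G$ are both infinite;
\item no conjugation-invariant norm on $G$ is stably unbounded, so that stable commutator length vanishes on $G$;
\item $B$ embeds in $G$; if $B$ is torsion-free, or of finite cohomological dimension, then so is $G$.
\end{enumerate}
\end{theoremA}

The growth in (1) is optimal, see Remark \ref{optimal}. Like every finitely presented simple group, $G$ has decidable word problem. Three properties of the group of \cite{M2} are not retained. An infinite finitely presented simple group cannot be a limit of hyperbolic groups under surjections. Dimension exactly $2$ and decidability of the conjugacy problem are not obtained here.

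The theorem contains the Boone--Higman conjecture, which was recently proved in \cite{OAI1}. That result is not used below. The simple groups of \cite{OAI1} are twisted Brin--Thompson groups, and they always have torsion.

The idea of the proof is as follows. Each of the infinitely many desired relators is written on the boundary of a large tiled disc, and the tiles are given finitely many colours. A Higman embedding derives all tiles of one colour from finitely many relations. Finitely many further relations express all the new generators in terms of $a$ and $b$. The desired relators themselves depend on the word problem of the resulting group, and this circle is closed by Kleene's recursion theorem.

The form of the relators, the edge count of Lemma \ref{weight}, and its application to surfaces are adapted from \cite{M1,M2}. Cycles of a labelled graph are used as faces in the manner of graphical small cancellation \cite{Oll}. A fixed-point argument for programs, applied to monoids, is also at the basis of \cite{OAI1}.

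\section{The presentation}

\subsection{Two tools}

Let $\omega=\sigma_1\sigma_2\sigma_3\cdots$, where $\sigma_j=(ab)^jb$. This infinite positive word contains neither $aa$ nor $bbb$. Denote by $\omega[M,j]$ its subword in positions $jM+1,\dots,(j+1)M$.

\begin{lemma}\label{omega}
A subword of length greater than $9\sqrt P$ of the first $P$ letters of $\omega$ occurs only once in $\omega$.
\end{lemma}
\begin{proof}
The word $\sigma_j$ has length $2j+1$ and starts at position $j^2$. The subword therefore meets at least four of the $\sigma_j$, and contains two consecutive occurrences of $bb$. The distance between them determines their position.
\end{proof}

\begin{lemma}\label{envelope}
Let a sequence of groups be given with computable finite generating sets and uniformly decidable word problem. For each group $F$ of the sequence one can compute a finite presentation of a group $K$, an embedding $F\le K$, and algorithms for the word problem in $K$ and for membership in $F$. If $F$ is torsion-free, or of finite cohomological dimension, then so is $K$.
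\end{lemma}
\begin{proof}
Two published results are used. First, a countable group with decidable word problem embeds, computably on generators, in a $2$-generated group with decidable word problem, so that membership in the image is decidable (\cite[Theorem 1]{D1}, see also \cite[Section 2]{D2}). Second, a finitely generated group with decidable word problem embeds without distortion in a finitely presented group with recursively bounded Dehn function \cite{BORS}. Apply these in turn to the free product of the sequence. The result is one finitely presented group $W$ with decidable word problem that contains every $F$, with uniformly decidable membership.

Torsion and dimension are now controlled by Mihailova's fibre product and Higman's rope trick (see \cite[IV.4, IV.7]{LS}). Add the generators of $F$ to those of $W$. Let $U_0$ be the free group on all these generators, and let $U\le U_0$ be the free group on those of $F$, so that $F=U/R$. The subgroup $M=\{(x,y):x=_Wy\}$ of $U_0\times U_0$ is generated by the diagonal generators and by the pairs $(1,r)$, where $r$ is a defining relator of $W$. Membership in $M$ is decidable. Identify $U$ with $U\times1$, so that $U\cap M=R$, and put
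$$T=\langle\,U_0\times U_0,\ t\mid [t,M]=1\,\rangle,\qquad J=\langle U,t^{-1}Ut\rangle\le T.$$
By Britton's lemma, $T$ has decidable word problem and $\langle U,t\rangle/R=F*\langle t\rangle$. The subgroup $J$ is the preimage of $F*t^{-1}Ft$. Let $\pi\colon J\to F$ be induced by projection onto the first free factor.

Membership in $J$ is decidable. Indeed, a reduced expression $x_0t^{\pm1}x_1\cdots$ can lie in $\langle U,t\rangle$ only if $x_0\in UM$. This can be tested, since $(x,y)\in UM$ exactly when $xy^{-1}$ represents an element of $F$ in $W$. If $x_0=um$, move $m$ across $t^{\pm1}$, delete $ut^{\pm1}$, and continue by induction. An element found to lie in $\langle U,t\rangle$ is then tested in $F*\langle t\rangle$.

Let $K$ be the HNN extension of $T\times F$ in which a letter $s$ conjugates $(j,1)$ to $(j,\pi(j))$ for $j\in J$. It suffices to impose these relations on the generators of $J$. The relations of $F$ are redundant: for $r\in R$ one has $r=t^{-1}rt$ in $T$, and conjugating this equality by $s$ gives $r=1$ in the second factor. So $K$ is finitely presented. Membership in both associated subgroups is decidable, and Britton's lemma gives the two algorithms. Finally, $K$ is built from free groups and $F$ by direct products and HNN extensions, which proves the last assertion.
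\end{proof}

\subsection{The group of a program}

Let $e$ be any program that prints a finite or infinite sequence of words $r_1,r_2,\dots$. Ignore its output from the first word that is not a cyclically reduced word over $\{a,b\}$ of length $4d$ with $d\ge25$. Let $T_n\ge n$ be the time at which $r_n$ is printed.

If $|r_n|=4d$, let the \emph{box} $D_n$ be the surface of the cube $[0,d]^3$ without its bottom, divided into unit squares called \emph{tiles}. Its boundary is called the \emph{rim} and is labelled by $r_n$. The other unit segments are called \emph{seams}. A \emph{rim tile} has three seams and one rim edge, and every other tile has four seams.

Assign to the tiles, greedily, numbers from $1$ to an absolute constant $C$, so that distinct tiles with centres at distance at most $20$ get different numbers. The \emph{colour} of a tile consists of its number and the letter $a$ or $b$ on its rim edge, the letter being $a$ if there is no rim edge. Thus the set of colours is $I=\{1,\dots,C\}\times\{a,b\}$. For each unordered pair of distinct colours $i,j$ take two new letters $a_{ij},b_{ij}$. Let the alphabet $A_i$ consist of the second coordinate of $i$ and all the letters $a_{ij},b_{ij}$ with $j\ne i$.

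Orient the seams of $D_n$ and number them from $1$ to $s_n$. Let $L_n$ be the least integer such that
$$L_n\ge T_n,\qquad L_n\ge(s_{n-1}+1)L_{n-1},\qquad 9\sqrt{(s_n+1)L_n}\le L_n/1000,$$
the middle condition being omitted for $n=1$. Subdivide the $p$th seam into $L_n$ edges and label it by $\omega[L_n,p]$ written in the letters $a_{ij},b_{ij}$, where $i,j$ are the colours on its two sides. All seams of all boxes use disjoint segments of $\omega$. The following properties hold.
\begin{itemize}
\item[(B1)] Seams with a common vertex have disjoint alphabets. Hence reduced paths in a box have reduced labels.
\item[(B2)] If a subpath of a seam of $D_n$ has more than $L_n/1000$ edges, then no other path in any box has the same label. This follows from (B1) and Lemma \ref{omega}.
\item[(B3)] The boxes with $L_n$ below a given bound can be listed, by running $e$ for that many steps.
\end{itemize}

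For $i\in I$, let $F_i$ be the group generated by $A_i$ whose relators are the boundary labels of all tiles of colour $i$ in all boxes. A seam lies on at most one such tile. By (B2), a piece of a relator coming from $D_n$ has length at most $L_n/500+1$. So the presentation satisfies $C'(1/6)$, and no relator is a proper power. It is therefore aspherical, and $F_i$ is torsion-free and of dimension at most $2$. By (B3), Dehn's algorithm solves its word problem uniformly in $e$ and $i$.

Let $K_i\ge F_i$ be given by Lemma \ref{envelope}, applied to the family indexed by all pairs $(e,i)$. Let $K_0$ be the free product of $\mathbb Z$ with a group given by that lemma for $B$, and put $A_0=\varnothing$ and $F_0=1$. For $i\in I\cup\{0\}$, choose effectively a finite set $Y_i$ of \emph{new} letters generating $K_i$ as a semigroup, and a finite presentation of $K_i$ on $A_i\sqcup Y_i$. The sets $Y_i$ are pairwise disjoint. Put $A=\bigcup A_i$ and $Y=\bigcup Y_i=\{y_1,\dots,y_{k_0}\}$.

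Put $f_0=10^5$. Whenever integers $k_n$ and $f_n$ have been chosen, let $M_n$ be the least positive integer congruent to $2$ modulo $4$ such that, with $\theta_n=f_n/M_n$ and $\rho_n=9\sqrt{(k_n+1)M_n}$,
\begin{equation}\label{parameters}
\theta_n\rho_n\le2^{-n},\qquad \theta_n\le\theta_{n-1},\qquad M_n\ge(k_{n-1}+1)M_{n-1}.
\end{equation}
The last two conditions are omitted for $n=0$. Note that $\theta_n\le1$. Put $u_{n,j}=\omega[M_n,j]$ for $1\le j\le k_n$. These words occupy disjoint segments of $\omega$. Define
\begin{equation}\label{presentation}
G(e)=\bigl\langle\,A\cup Y\bigm|\text{the relators of all }K_i,\quad y_j^{-1}a\,u_{0,j}\,b\ \ (1\le j\le k_0)\,\bigr\rangle .
\end{equation}
This presentation is finite. The words $y_j^{-1}au_{0,j}b$ are called the \emph{relators of rank $0$}. Every tile label is trivial in $G(e)$, and hence
$$r_n=1\ \text{ in $G(e)$ for all $n$.}$$

Call a word \emph{admissible} if it is a positive word in $a,b$ that begins with $a$, ends with $b$, and has length divisible by $4$. The words $au_{0,j}b$ are admissible and generate $G(e)$ as a semigroup. So every element of $G(e)$ is represented by an admissible word.

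\subsection{The choice of the program}

Let $\delta(P)$ be the greatest $A_i$-length of an element of $F_i$ that has length at most $P$ over $A_i\cup Y_i$, the maximum being taken over all $i$. Put
$$\beta(P,Q)=Q+P+\delta(P)+10^6P^2.$$
Let $\Lambda(P,Q)$ be the result of applying the map $x\mapsto x+\beta(x,Q)$ to $P$ successively $140P$ times. For every $e$ these functions are total, and they are computable uniformly in $e$.

Given $e$, the following procedure prints words $r_1',r_2',\dots$. It runs through all triples $(v,z,m)$, where $v,z$ are admissible and $m\ge0$ is an integer. Suppose that $n-1$ words have been printed when it reaches $(v,z,m)$.

\smallskip\noindent\emph{Step 1.} Let $P=2|v|$, and let $Q$ be the greatest length of a relator of rank $0$ or of a word already printed. Search for a van Kampen diagram with boundary label $v$ or $v^2$ and with at most $140P$ faces, each of perimeter at most $\Lambda(P,Q)$. The allowed face labels are:
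\begin{itemize}
\item words over some $A_i\cup Y_i$ that are trivial in $K_i$;
\item labels of closed paths in boxes $D_j$ with $L_j\le\Lambda(P,Q)$;
\item relators of rank $0$, and words already printed.
\end{itemize}
This search is finite and effective. If it succeeds, \emph{skip} the triple.

\smallskip\noindent\emph{Step 2.} Otherwise put $v_n=v$ and
$$f_n=f_{n-1}+10^5\bigl(4+|v|+(m+1)|z|\bigr).$$
Let $k_n$ be the least multiple of $200$ that exceeds $k_{n-1}$ and satisfies
\begin{equation}\label{kn}
\psi(k_n/200)\ge(1+f_1+\dots+f_n)^2.
\end{equation}
With $c_j=a$ for odd $j$ and $c_j=b$ for even $j$, print
\begin{equation}\label{relator}
r_n'=\Bigl(\prod_{j=1}^{k_n}(c_ju_{n,j}a)\,v\,(c_ju_{n,j}a)^{-1}\Bigr)\,z^{mk_n+1}.
\end{equation}
This word is cyclically reduced as written, and its length is divisible by $4$ and exceeds $100$.

\smallskip
By Kleene's recursion theorem \cite[Chapter 11]{Rog}, some program $e$ prints the same sequence as this procedure does when given $e$. Fix such an $e$ and put $G=G(e)$. Then $r_n'=r_n$ for all $n$, and this word is called the \emph{relator of rank $n$}.

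\begin{proposition}\label{upper}
If $x\in G$ and $x^2\ne1$, then $x$ normally generates $G$. If such an $x$ exists, then $G$ has no stably unbounded conjugation-invariant norm.
\end{proposition}
\begin{proof}
Let an admissible word $v$ represent $x$. All face labels allowed in Step 1 are trivial in $G$, so no triple $(v,z,m)$ is skipped. The triples with $m=0$ show that every $z$ lies in the normal closure of $x$. For any norm $\nu$, the triple $(v,z,m)$ gives $\nu(z^{mk+1})\le k\nu(x)$ for some $k\ge1$. Hence $\lim_p\nu(z^p)/p\le\nu(x)/m$ for every $m\ge1$.
\end{proof}

It is not yet known that $G$ is nontrivial, nor that $v_n^2\ne1$ in $G$. Neither fact is assumed in the next two sections.

\section{Maps and diagrams}

Let $X_i$ be a $K(K_i,1)$ complex whose $1$-skeleton is the rose on $A_i\cup Y_i$. Form $X$ by gluing these complexes to the rose on $A\cup Y$ and attaching a $2$-cell for each relator of rank $0$. Then $\pi_1X=G$. Fix a label-preserving map of each box to $X$ that sends the tiles of colour $i$ into $X_i$.

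\begin{definition}
A \emph{map} is a closed connected surface with a non-empty finite graph in it. The graph has no isolated vertices, but need not be connected. Cutting along the graph produces compact connected surfaces, called \emph{faces}.

A \emph{diagram} $\Delta$ is a map whose oriented edges are labelled over $A\cup Y$ and each of whose faces is declared to be of one of the following kinds.
\begin{itemize}
\item An \emph{outer face} is a disc with an arbitrary boundary label, called the \emph{outer label}. There is at most one outer face. The other faces are \emph{inner}.
\item A \emph{$K$-face of colour $i\in I\cup\{0\}$} is any surface with boundary labelled over $A_i\cup Y_i$, together with a map to $X_i$ extending the labelling.
\item A \emph{$D$-face} is a disc whose boundary is identified with an equally labelled closed path in a box.
\item An \emph{$R$-face of rank $n\ge0$} is a disc labelled by a relator of rank $n$.
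\end{itemize}
Put $g=g(\Delta)=2-\chi$, where $\chi$ is the Euler characteristic of the surface. A \emph{disc diagram} is a diagram on the sphere that has an outer face.
\end{definition}

The complement of the outer face is mapped to $X$, a $D$-face or an $R$-face of positive rank being mapped through its box. So the outer label of a disc diagram is trivial in $G$. Conversely, the usual van Kampen construction gives a disc diagram for every non-empty word that is trivial in $G$. For a product of $c$ commutators it gives an orientable diagram with $g\le2c$, and for a product of $c$ squares a diagram with $g\le c$. If $\pi_2X\ne0$, it gives a spherical diagram without outer face that is \emph{essential}, that is, not null-homotopic in $X$. (Compare \cite[Section 3]{M2}.)

The \emph{complexity} of a diagram is the quadruple formed by the total perimeter of its $K$-faces, that of its $D$-faces, that of its $R$-faces, and minus the number of its $D$-faces. Complexities are well ordered lexicographically, since the last entry is bounded in terms of the second.

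\begin{definition}
A diagram is \emph{reduced} if the following conditions hold.
\begin{itemize}
\item[(R1)] No edge has $K$-faces of the same colour on both sides. On a $K$-face of colour $i$, every boundary subpath labelled over $A_i$ is labelled by a geodesic word of $F_i$.
\item[(R2)] The boundary of each $D$-face is a simple cycle in its box and contains at most half of the rim edges. No edge has $D$-faces on both sides that identify it with the same edge of the same box.
\item[(R3)] If the boundary of a $D$-face is that of a tile of colour $i$, then at most half of its edges have a $K$-face of colour $i$ on the other side.
\item[(R4)] No edge has $R$-faces on both sides that identify it with the same position of the same relator.
\end{itemize}
\end{definition}

\begin{lemma}\label{reduce}
A diagram that is not reduced can be replaced by one of smaller complexity, without increasing $g$ or losing orientability, in each of the following situations.
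\begin{enumerate}
\item It has an outer face, and the outer label is to be preserved.
\item It is an essential spherical diagram, and is to remain one.
\end{enumerate}
In the first case, if the outer boundary is labelled over $Y_i$ and coincides with a whole boundary circle of a $K$-face of colour $i$, then this property is preserved too.
\end{lemma}
\begin{proof}
Thicken vertices into discs and edges into bands. A singular van Kampen diagram then becomes a genuine disc, and a free cancellation is realized by a band. One of the following moves applies.

If an edge has $K$-faces of the same colour on both sides, erase it. If a boundary subpath of a $K$-face is equal in $F_i$ to a shorter word, insert along it, inside the face, a van Kampen diagram over $F_i$ for this equality, and declare the inserted tiles to be $D$-faces. If (R3) fails, declare the tile to be a $K$-face of colour $i$ and erase the edges it shares with such faces. These moves lower the first entry of the complexity.

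If the boundary of a $D$-face backtracks, cancel the two edges. If it is reduced but passes twice through a vertex of the box, pinch the face into two. If two $D$-faces violate the second part of (R2), erase the edge in question; they are distinct once boundaries are simple. Suppose that a simple cycle $\gamma$ in $D_n$ has $\mu>|r_n|/2$ rim edges. Close $D_n$ into a sphere by an $R$-face, and replace the $D$-face bounded by $\gamma$ by the side of $\gamma$ that contains this $R$-face. That side consists of the $R$-face and of $D$-faces of total perimeter $(|\gamma|-\mu)+(|r_n|-\mu)<|\gamma|$. Finally, if (R4) fails, replace the two faces by bands.

Each move lowers the complexity and changes the map to $X$ by a homotopy. It may create closed bands, thickened vertices that are not discs, or boundary circles of faces that carry no edge. In that case cut along the boundary circles of the thickened vertices concerned, which are mapped to the base point, and cap them by discs. The resulting components have no larger $g$, and are orientable if the surface was. Keep the component that contains the outer face, or an essential one. A sphere on which no face has an edge is not essential, because the $X_i$, the boxes, and the rose are aspherical. No move alters a boundary circle such as the one in the last assertion.
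\end{proof}

In a reduced diagram every $K$-face that is a disc has a $Y$-edge, by (R1) and because $F_i\le K_i$. The other side of this edge belongs to the outer face or to an $R$-face of rank $0$.

A vertex of degree $1$ in a reduced diagram can occur only where the outer label is not cyclically reduced. Repeated deletion of such vertices with their edges is called \emph{pruning}. From now on reduced diagrams are assumed to be pruned.

A \emph{subdiagram} of $\Delta$ is the disc diagram obtained from a contractible union of vertices, edges, and closed inner faces, with at least one face, by surrounding it with a new outer face and pruning. Subdiagrams of reduced diagrams are reduced.

\begin{definition}
A diagram $\Delta$ is \emph{sound} if no subdiagram that omits an inner face of $\Delta$ has as its outer label a word in $a,b$ conjugate in the free group to some $v_n^{\pm1}$ or $v_n^{\pm2}$.
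\end{definition}

Subdiagrams of sound diagrams are sound.

\section{Technical lemmas}

In this section $\Delta$ is a reduced diagram. A \emph{corner} of a face is an occurrence of a vertex on its boundary. It is \emph{proper} if the vertex has degree at least $3$. Proper corners cut the boundary of a face into \emph{arcs}, and a boundary circle without proper corners counts as one arc. Each arc \emph{borders} a single face, the one on its other side.

\subsection{Faces coming from boxes}

Let $\Pi$ be a $D$-face, and let $L$ be the length of the seams of its box. Denote by $\ell=\ell(\Pi)\ge3$ the number of seams on its boundary, and by $\mu=\mu(\Pi)$ the number of rim edges. For an arc $p$ of $\Pi$, let $\|p\|$ be the number of edges of $p$ that belong to seams. A \emph{$K$-arc} is an arc that borders a $K$-face.

\begin{lemma}\label{arcs}
\leavevmode
\begin{enumerate}
\item $\mu\le\ell$.
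\item If $p$ borders a $D$-face or an $R$-face, then $\|p\|\le L/500$.
\item If $p$ borders a $K$-face of colour $i$, then $\|p\|\le4L$. If moreover $\ell\le8$ and $\|p\|>0$, then all seam edges of $p$ lie on one tile of colour $i$, and $\|p\|$ is at most half the perimeter of that tile.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let the box have side $d$, so that $\mu\le2d$. Assume $\mu>0$. If the cycle reaches the top of the box, it has at least $2d$ vertical seams. Otherwise project it to the rim. If the projection has degree zero, a seam of the cycle lies above each of its rim edges. If not, one lies above each of the $4d-\mu\ge\mu$ other rim edges.

(2) An $R$-face has no seam letters. If $p$ borders a $D$-face, then by (B2) and (R2) it has at most $L/1000$ consecutive edges in any seam. So it contains no whole seam, and meets seams only at its two ends.

(3) Call a maximal subpath of $p$ made of seam edges a \emph{run}. Every seam met by $p$ lies on a tile of colour $i$. For consecutive seams these tiles coincide, by the choice of the colouring. So a run lies on one such tile, and by (R1) it covers at most half of its perimeter. A run with rim edges at both ends would consist of all three seams of a rim tile, which is too long. Hence there are at most two runs, and $\|p\|\le4L$.

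If there are two runs and $\ell\le8$, they are joined by at most $8$ rim edges. Their tiles then coincide, and they are joined by the rim edge of this tile. Now (R1) applies to the whole of $p$.
\end{proof}

Call a face \emph{irregular} in the following two cases:
\begin{itemize}
\item it is a $D$-face with an arc $p$ that borders the outer face and satisfies $\|p\|>L/500$;
\item it is a $K$-face that is a disc, and all its $Y$-edges lie on the outer face.
\end{itemize}
Let $t_D$ be the number of edges shared by the outer face with irregular $D$-faces. Let $t$ be $t_D$ plus the number of irregular $K$-faces. Thus $t=0$ if the outer label is a word in $a,b$, or if there is no outer face. Let $n_R$ be the number of $R$-faces, let $n_K$ be the number of $K$-faces that are discs, and put
$$N=n_R+t+g.$$
An $R$-face has at most one $Y$-edge, so $n_K\le n_R+t-t_D$.

\begin{lemma}[Curvature Lemma]\label{curvature}
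One has
\begin{equation}\label{ell}
\sum_{D\text{-faces }\Pi}\ell(\Pi)\le84(n_R+n_K+g-1)+126\,t_D.
\end{equation}
Moreover, $N\ge1$ and $\sum\ell(\Pi)\le200N$. At most $70N$ inner faces are discs, and there are at most $500N$ proper corners.
\end{lemma}
\begin{proof}
Call the $K$-faces and the outer face \emph{flat}, and call an arc flat if it borders a flat face. Give the angle $\pi$ to all corners of flat faces and to all corners that are not proper. Give any other corner the angle $0$, $\pi/2$, or $2\pi/3$, according as two, one, or none of the two arcs meeting there are flat.

The angles at every vertex add up to at least $2\pi$. This is clear in degree $2$, and also when at least two or none of the corners belong to flat faces. If exactly one does, its two neighbours have angle $\pi/2$ each. Put
$$\kappa(\Pi)=2\pi\chi(\Pi)-\sum_{\text{corners of }\Pi}(\pi-\text{angle}).$$
Euler's formula gives $\sum_\Pi\kappa(\Pi)\ge2\pi(2-g)$. Discs have $\kappa\le2\pi$, and other faces have $\kappa\le0$.

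Let $\Pi$ be a $D$-face. Let $\phi$ be the number of its flat arcs, and $c$ the number of its proper corners between two non-flat arcs. If it has no proper corners, put $\phi=c=0$. With $x=3\phi+c$ one has $\kappa(\Pi)=2\pi-\pi x/3$. If there are proper corners, then there are at most $\phi+c$ non-flat arcs.

\emph{Claim: if $\Pi$ is not irregular, then $x\ge7$.} Suppose $x\le6$. Then $\Pi$ has at most $6$ arcs, and at most $2$ of them are $K$-arcs. By Lemma \ref{arcs}(2), the $K$-arcs contain at least
\begin{equation}\label{cover}
\ell L-6L/500
\end{equation}
seam edges. The first part of Lemma \ref{arcs}(3) gives $\ell\le8$, and then the second gives $\ell\le4$. A simple cycle with $\mu\le\ell\le4$ bounds one tile or two adjacent rim tiles.

In the case of two rim tiles, $\ell=4$. Some $K$-arc meets a vertical seam, and such a seam lies on rim tiles only. So the $K$-arcs contain at most $(3L+1)/2+2L$ seam edges.

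In the case of one tile, the $K$-arcs of its own colour contain together at most $(\ell L+1)/2$ edges, by (R3). A $K$-arc of another colour contains at most $L$ seam edges, since two tiles share at most one seam.

In both cases the total is at most $(\ell-\frac12)L+1$, contrary to \eqref{cover}. The claim follows.

If $\Pi$ is not irregular, Lemma \ref{arcs} now gives $\ell\le5\phi+c\le2x$. Hence $\kappa(\Pi)\le-\pi x/21\le-\pi\ell/42$. If $\Pi$ is irregular and shares $t_\Pi\ge1$ edges with the outer face, then $\ell\le2x+t_\Pi$, and so $\kappa(\Pi)\le3\pi t_\Pi-\pi\ell/42$. Summation gives
$$2\pi(2-g)\le2\pi(1+n_R+n_K)+3\pi t_D-\frac{\pi}{42}\sum\ell(\Pi),$$
which is \eqref{ell}.

The right side of \eqref{ell} is at most $200N-84$. So $N\ge1$, and at most $n_R+n_K+200N/3\le70N$ inner faces are discs. Finally, apply Euler's formula with the angle $2\pi/3$ at all proper corners and $\pi$ at the others. It bounds the number of proper corners by $6(70N+1-2+g)\le500N$.
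\end{proof}

\subsection{Faces coming from relators}

The \emph{blocks} of an $R$-face are the boundary subpaths that correspond to the displayed words $u_{n,j}^{\pm1}$ in \eqref{presentation} or \eqref{relator}. The rest of its boundary is \emph{filler}. Give weight $\theta_n$ to each side of an edge that belongs to a block of rank $n$, so that a whole block has weight $f_n\ge10^5$. Let $S$ be the total weight in $\Delta$. Then the number of blocks, and hence $n_R$, is at most $S/10^5$. By the choice of $f_n$, the total length of filler is at most $S/100$.

A \emph{marking} of $\Delta$ is a choice of at most two non-overlapping subpaths of the outer boundary with reduced labels in $a,b$, subject to the following condition: for every $n$, these labels and their inverses have no common subword longer than $\rho_n$ with any block of rank $n$ in $\Delta$. Let $\xi$ be the number of unmarked edges that the outer face shares with $R$-faces. Put
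$$\Phi(g)=1+\sum_{n\ge1,\ k_n<100g}f_n .$$

\begin{lemma}[Weight Lemma]\label{weight}
If $\Delta$ is sound, then for every marking
$$S\le3000\bigl(\xi+t+g\,\Phi(g)\bigr).$$
\end{lemma}
\begin{proof}
Use induction on $n_R$, the case $n_R=0$ being trivial.

The following construction is used twice. Choose $V\ge1$ faces that are discs, called \emph{nodes}, and $E$ edges with nodes on both sides. Put a point in each node, and join these points by a \emph{link} across each chosen edge. Suppose that at most $s$ complementary components of this graph are discs with fewer than three sides. Then $2-g\le V-E+2E/3+s$, that is,
\begin{equation}\label{links}
E\le3(V+s+g-2).
\end{equation}
The vertices, edges, and faces lying entirely in a disc component form a contractible set. Its boundary consists of one boundary subpath of a node for each side of the component. These subpaths are called \emph{sectors}.

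The weight $S$ is now divided according to what lies across each edge.

\smallskip\emph{Filler and unmarked outer edges.} These account for weight at most $S/100+\xi$.

\smallskip\emph{$D$-faces and $K$-faces.} By Lemmas \ref{arcs}(1) and \ref{curvature}, at most $200N$ block edges border $D$-faces. An alphabet $A_i$ contains only one of $a,b$, whereas any three consecutive letters of $\omega$ include both. So an arc of an $R$-face that borders a $K$-face starts at a proper corner and has at most $4$ block edges. These faces account for weight at most
$$200N+4\cdot500N\le0.03\,S+2200(t+g).$$

\smallskip\emph{Twin edges.} Call an edge a \emph{twin} if both its sides lie in blocks and correspond to the same position of $\omega$. By (R4), one side lies in some $u_{n,j}$ and the other in $u_{n,j}^{-1}$, where $n\ge1$.

Fix a rank $n\ge1$ that occurs in $\Delta$, and fix $p\in\{1,\dots,M_n\}$. Take as nodes the $V$ faces of rank $n$. Draw links across the twins that correspond to the $p$th letter of some $u_{n,j}$. At most $V+1$ components contain the outer face or a corner of a node at which the word $r_n$ starts.

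Suppose that some other component is a disc with $d\in\{1,2\}$ sides. The two sides of a twin read it in opposite directions. So all sectors are traversed in the direction of $r_n$ when one goes round the disc suitably. The index $j$ does not decrease along a sector and does not change across a link, so it is constant. Each sector therefore runs from $u_{n,j}$ to $u_{n,j}^{-1}$ and has label $(u'a)v_n(u'a)^{-1}$, where $u'$ is the part of $u_{n,j}$ after its $p$th letter. The boundary label is then conjugate to $v_n^d$, contrary to soundness.

Thus $E\le6V+3g$ by \eqref{links}. Summing over $p$, the twins of rank $n$ carry weight at most $12Vf_n+6gf_n$. The faces of rank $n$ have total weight $S_n=2k_nVf_n$. As $k_n\ge200$, the first term is at most $0.03\,S_n$. So is the second if $k_n\ge100g$. All twins together carry weight at most $0.06\,S+6g(\Phi(g)-1)$.

\smallskip\emph{Contacts.} The remaining weighted edges fall into \emph{contacts}. These are maximal paths without twins, with intermediate vertices of degree $2$, that lie in a block on one side and in a block or a marked path on the other. Let $n$ be the least rank of a block involved in a contact. By Lemma \ref{omega} and the definition of a marking, the contact has length at most $\rho_n$. By \eqref{parameters}, it carries weight at most $2\theta_n\rho_n\le2^{1-n}$.

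Fix a rank $n$ that occurs in $\Delta$. Take as nodes the $R$-faces of rank at least $n$, together with the outer face if there is one. Draw a link across one edge of each contact between nodes. If $\sigma\ge1$ is the number of blocks in $\Delta$, then $V\le\sigma+1$. At most $2\sigma+4$ components contain a corner of a node at which a block or a marked path ends.

Suppose that some other component is a disc with fewer than three sides. Each of its sectors lies, together with the two adjacent crossed edges, within a single block or marked path. One side is impossible, since a block does not contain both a letter and its inverse. So there are two sectors $p,q$, joining two different contacts.

Suppose that the component contains a face. It then gives a subdiagram with fewer $R$-faces than $\Delta$, all of rank less than $n$. By Lemma \ref{omega}, the parts of $p$ and $q$ that survive pruning form a marking of it, with $\xi=t=g=0$. By induction the subdiagram has no $R$-faces. So it has $N=0$, contrary to Lemma \ref{curvature}. Hence $p$ and $q$ bound a tree. Being reduced, they coincide, and the two contacts are parts of a single one. This is again a contradiction.

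Now \eqref{links} gives $E\le9\sigma+9+3g\le18\sigma+3g$. Summing over $n$, all contacts carry weight at most $4(18\sigma+3g)\le S/100+12g$.

\smallskip
Altogether $S\le0.11\,S+\xi+2200\,t+2212\,g\,\Phi(g)$, and the lemma follows.
\end{proof}

\subsection{A computable bound for disc diagrams}

The preceding lemmas do not bound the perimeters of $K$-faces and $D$-faces. Such a bound is needed to justify Step 1.

Let $\Xi$ be a $K$-face of a disc diagram. If $\Xi$ is not a disc, its \emph{pockets} are the components of its complement that do not contain the outer face. If $\Xi$ is a disc that shares edges with the outer face, take these two faces as nodes and draw links across all their common edges. The complementary components are discs with two sides. Those whose sector on $\Xi$ contains an edge are the \emph{pockets} of $\Xi$.

In both cases a pocket is bounded by a path $p$ on $\Xi$ that has no edge on the outer face, and by a possibly trivial subpath of the outer boundary. By (R1), it contains an inner face. Passing to an innermost one shows that it contains a face that is a disc.

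\begin{lemma}\label{pocket}
In a sound reduced disc diagram, every pocket contains an irregular face or an $R$-face that shares an edge with the outer face. In particular, all $K$-faces are discs.
\end{lemma}
\begin{proof}
Suppose that a pocket of a face $\Xi$ of colour $i$ contains no such face. Take the contents of the pocket, and attach along $p$ a new $K$-face of colour $i$: a disc, the rest of whose boundary is labelled by a suitable non-empty word over $Y_i$. Surround the result by an outer face.

The new diagram is reduced. It is sound, because a subdiagram with outer label in $a,b$ cannot contain the new face. That face is its only irregular face, so $t=1$ and $t_D=0$. With the empty marking, $\xi=0$. By Lemma \ref{weight}, $S\le3000<10^5$, so $n_R=0$ and $n_K=1$. By \eqref{ell}, there are no $D$-faces. So no face in the pocket is a disc, a contradiction.

If $\Xi$ is not a disc, then it has a pocket, and no face in this pocket shares an edge with the outer face. This proves the second assertion.
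\end{proof}

\begin{lemma}\label{bound}
Let $\Delta$ be a sound reduced disc diagram whose outer label has length at most $P$ and whose $R$-faces have perimeter at most $Q$. Then $S\le3000P$, and $\Delta$ has at most $140P$ inner faces, each of perimeter at most $\Lambda(P,Q)$.
\end{lemma}
\begin{proof}
With the empty marking, $\xi+t\le P$. So $S\le3000P$ and $N\le2P$. The number of inner faces is then at most $140P$, by Lemmas \ref{curvature} and \ref{pocket}.

It suffices to find an inner face of perimeter at most $\beta(P,Q)$ that shares an edge with the outer face. Indeed, deleting this face and this edge leaves a subdiagram with outer label of length at most $P+\beta(P,Q)$, and the argument can be repeated until no faces remain.

Suppose that there is no such face. Then no $R$-face shares an edge with the outer face. An irregular $D$-face would have $L<500P$, and hence perimeter at most $\ell(L+1)\le400P\cdot500P$. So there is none.

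Let $\Xi$ be an irregular $K$-face. If it had at most one pocket, its boundary would consist of a path of at most $P$ outer edges and a path without $Y$-edges. The latter is geodesic in $F_i$, so the perimeter would be at most $P+\delta(P)$. Hence $\Xi$ has at least two pockets.

If irregular faces exist, choose among all their pockets one with the fewest faces. By Lemma \ref{pocket} it contains an irregular face $\Xi'$. All links from $\Xi'$ to the outer face can be drawn inside the chosen pocket. So all pockets of $\Xi'$, except at most one, lie inside it and have fewer faces. This contradicts the choice.

Thus $\xi=t=0$. By Lemma \ref{weight}, $N=0$, contrary to Lemma \ref{curvature}.
\end{proof}

\section{Proof of the main theorem}

\begin{lemma}\label{sound}
For every $n\ge1$, $v_n^2\ne1$ in $G$. Consequently, every diagram is sound.
\end{lemma}
\begin{proof}
Suppose not. Among all $n$ and all disc diagrams with outer label $v_n$ or $v_n^2$, choose a diagram $\Delta$ of least complexity. It is reduced by Lemma \ref{reduce}. It is also sound. Indeed, a subdiagram violating soundness would have smaller complexity, and its outer label could be turned into some $v_j$ or $v_j^2$ by inversion, cyclic shift, and free cancellation, which create no faces.

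Put $P=2|v_n|$. By Lemma \ref{bound}, $S\le3000P<f_n$, so all $R$-faces of $\Delta$ have rank less than $n$. Their perimeters are thus at most the number $Q$ used in Step 1 for the triple that produced $r_n$. By Lemmas \ref{pocket} and \ref{bound}, $\Delta$ is an ordinary van Kampen diagram with at most $140P$ faces, each of perimeter at most $\Lambda(P,Q)$. Each $D$-face contains a whole seam, so its box has $L_j\le\Lambda(P,Q)$. Hence Step 1 would have found $\Delta$ and skipped the triple, a contradiction.
\end{proof}

\begin{proposition}\label{aspherical}
Each $K_i$ embeds in $G$, and $X$ is aspherical. Every subgroup of $G$ of prime order fixes exactly one point of $\bigsqcup_iG/K_i$. Statement \textup{(4)} of the Main Theorem holds.
\end{proposition}
\begin{proof}
Let a non-empty word over $Y_i$ be trivial in $G$. Take a disc diagram for it, and insert an annular $K$-face of colour $i$ along the outer boundary. By Lemma \ref{reduce}, there is a reduced disc diagram with the same outer label whose outer boundary is a boundary circle of a $K$-face of colour $i$. By Lemma \ref{pocket} this face is a disc. So the word is trivial in $K_i$.

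If $\pi_2X\ne0$, there is a reduced essential spherical diagram. It has $\xi=t=g=0$, so $N=0$ by Lemma \ref{weight}, which is impossible. Hence $H_2(\tilde X)=0$ for the universal cover $\tilde X$.

In degrees at least $2$, the cellular chain complex of $\tilde X$ is a direct sum. Its summands are the chain complexes of copies of the contractible spaces $\tilde X_i$, one for each coset of $K_i$, and a free module in degree $2$ coming from the relators of rank $0$. So $H_n(\tilde X)=0$ for $n\ge3$ as well, and $\tilde X$ is contractible.

The same decomposition gives $H^n(G;M)\cong\prod_iH^n(K_i;M)$ for $n\ge3$ and every $G$-module $M$. For a subgroup $Z$ of prime order, it shows that $H_3(Z)\cong Z$ is a direct sum of copies of $H_3(Z)$, one for each fixed coset. So there is exactly one fixed coset, and $Z$ is conjugate into some $K_i$. Statement (4) now follows from Lemma \ref{envelope} and the choice of the groups $K_i$.
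\end{proof}

Call a non-empty cyclically reduced word in the symbols $a^2b^2$ and $b^2a^2$ an \emph{$H$-word}. It is also cyclically reduced as a word in $a,b$. As a cyclic word, it has all exponents of $a$ and $b$ equal to $\pm2$ or $\pm4$.

\begin{lemma}\label{boundary}
Let the outer label of a reduced diagram be an $H$-word $w$. Suppose that every arc of the outer face that borders the outer face has length at most $\lambda$, where $\lambda\ge8$. Then
$$|w|\le2000\,\lambda\,g\,\Phi(g).$$
\end{lemma}
\begin{proof}
The cyclic words $w^{\pm1}$ do not contain $bab$, so their common subwords with $\omega$ have length at most $4$. The whole outer boundary can therefore be marked, and $\xi=t=0$. Lemma \ref{weight} gives $S\le3000g\Phi(g)$, and so $1\le N\le2g\Phi(g)$.

At most $S$ outer edges border filler, and at most $200N$ border $D$-faces. The outer face has at most $500N$ arcs. Each of them contains at most $\lambda$ other edges: at most $8$ block edges if it borders an $R$-face, at most $4$ edges if it borders a $K$-face, and at most $\lambda$ if it borders the outer face. Hence $|w|\le S+200N+500N\lambda$.
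\end{proof}

\begin{proposition}\label{commutators}
Statement \textup{(1)} of the Main Theorem holds.
\end{proposition}
\begin{proof}
Let $w$ be an $H$-word, and suppose that $w^n$ is a product of $c\ge0$ commutators in $G$. Take a reduced orientable diagram with outer label $w^n$ and $g\le2c$. By orientability, an arc along which the outer face borders itself is labelled by a subword of both a power of $w$ and a power of $w^{-1}$. It is shorter than $w$, because $w$ is not conjugate to $w^{-1}$ in the free group. Lemma \ref{boundary} with $\lambda=2|w|$ gives
\begin{equation}\label{growth}
n\le4000\,g\,\Phi(g).
\end{equation}
In particular $c\ne0$, so $a^2b^2$ and $b^2a^2$ form a basis of a free subgroup $H$. Every nontrivial element of $H$ is conjugate to an $H$-word.

Suppose that $c<n/\psi(n)$. Then $g<2n$, so every $j$ that contributes to $\Phi(g)$ has $k_j/200<n$. By \eqref{kn}, $\Phi(g)\le\sqrt{\psi(n)}$. Now \eqref{growth} gives $\psi(n)\le8000^2$, which bounds $n$ independently of $w$.
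\end{proof}

\begin{proposition}\label{squares}
Statement \textup{(2)} of the Main Theorem holds.
\end{proposition}
\begin{proof}
Consider the $H$-words
$$w_p=\prod_{j=1}^p(a^2b^2)^j\,b^2a^2,\qquad |w_p|\ge2p^2.$$
Each factor contains $b^4$ once, and the distances between cyclically consecutive occurrences of $b^4$ are all different. So a word that occurs at two different places in the cyclic word $w_p$ has length at most $12(p+1)$. Being positive, $w_p$ has no common subword with its inverse.

If $w_p$ is a product of $c$ squares, there is a reduced diagram with outer label $w_p$ and $g\le c$. By Lemma \ref{boundary},
$$2p^2\le24000(p+1)\,c\,\Phi(c).$$
Hence $\sql_G(w_p)\to\infty$. Since a commutator is a product of three squares, $\cl_G(w_p)\to\infty$ too. These lengths are finite, because $G$ is perfect by the next proposition, which does not use the present one.
\end{proof}

\begin{proposition}\label{simple}
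The group $G$ is perfect and simple, and statement \textup{(3)} of the Main Theorem holds.
\end{proposition}
\begin{proof}
By Proposition \ref{commutators}, the commutator of $a^2b^2$ and $b^2a^2$ has infinite order. By Proposition \ref{upper}, $G$ is perfect and (3) holds.

Suppose that $G$ has a nontrivial proper normal subgroup. By Proposition \ref{upper} it has exponent $2$, and so it is abelian. Each of its involutions fixes a unique coset in $\bigsqcup_iG/K_i$. Since they commute, they all fix the same one. It is a coset of $K_0$, as the other $K_i$ are torsion-free. By normality it is fixed by $G$, so $G=K_0$. But $K_0$ maps onto $\mathbb Z$, while $G$ is perfect.
\end{proof}

The group $G$ has the finite presentation \eqref{presentation} and is generated by $a$ and $b$. Propositions \ref{aspherical}, \ref{commutators}, \ref{squares}, and \ref{simple} complete the proof of the Main Theorem.

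\begin{remark}\label{optimal}
Neither unboundedness nor computability of $\psi$ can be dropped. Let $h$ have stable commutator length zero in a finitely presented perfect group. For each $j$, a search finds $p_j$ with $\cl(h^{p_j})\le p_j/(2j)$. Then $\cl(h^n)\le n/j$ for all $n\ge2jp_j\cl(h)$. So $\cl(h^n)\le n/\psi'(n)$ for all large $n$, where $\psi'$ is some computable non-decreasing unbounded function. There are non-decreasing unbounded functions that are eventually smaller than every such $\psi'$.
\end{remark}

\end{document}
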